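\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ff}{\mathbf{f}}
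\newcommand{\sL}{\mathscr{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\title[$F$-injectivity and ordinary primes]{$F$-injectivity and ordinary primes of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a totally real number field and let $\ff$ be a Hilbert newform over $K$ of cohomological weight, with at least one weight $\geq 3$. We show that $\ff$ has infinitely many ordinary primes of degree one, and that these can be found above rational primes that split completely in any given totally real field. As a corollary, the weak ordinarity conjecture of Musta\c{t}\u{a} and Srinivas holds for every rigid Calabi--Yau threefold defined over a totally real field. We also prove the conjecture that Du Bois singularities have dense $F$-injective type for cones over these threefolds, and over a larger class of varieties with Hilbert modular cohomology.
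\end{abstract}
\maketitle

\section{Introduction}

Du Bois singularities are defined by Hodge theory, and $F$-injective singularities by the Frobenius action on local cohomology, yet the two classes share many properties. For example, Ma proved in \cite{Ma} that $F$-injective local rings with finite local cohomology are Buchsbaum, and that the same holds for normal standard graded Du Bois rings. He observed that the grading could be removed if one knew the following conjecture, which goes back to Schwede \cite{Schwede}.

\begin{conjecture}[{\it cf.} Conjecture 4.6 in \cite{Ma}]\label{conj}
In characteristic $0$, Du Bois singularities are exactly the singularities of dense $F$-injective type.
\end{conjecture}

The consequence for Buchsbaum rings was later obtained directly in \cite{BMS}, but the conjecture is still open. Dense $F$-injective type implies Du Bois by \cite{Schwede}. By \cite{BST}, the converse is equivalent to the {\it weak ordinarity conjecture} of \cite{MS}. For a smooth projective variety $X$ over a number field, the latter predicts that there are infinitely many primes $\p$ for which Frobenius is bijective on every $H^i(X_\p,\OO_{X_\p})$.

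This is known for abelian surfaces and K3 surfaces \cite{Ogus,BZ}, which is what allows Fujino and Takagi to treat isolated log canonical threefold singularities \cite{FT}. The proofs compare the divisibility of a Frobenius trace by $p$ with the Weil bound, and this comparison breaks down in cohomological degree $\geq3$. The difficulty is already present for motives of rank two. Over totally real fields it becomes the problem of finding infinitely many ordinary primes for a Hilbert modular form. In low weight this can be done with the Weil bound: see \cite{Gee} for elliptic modular forms of weight $2$ and $3$, and \cite{Suh} for Hilbert modular forms of parallel weight $2$. In higher weight, the closest earlier work is the recent preprint \cite{Delta}. It shows that the ordinary primes of Ramanujan's form $\Delta$ have lower density greater than $1/500$.

We treat all totally real fields, and we allow non-parallel weights. Let $K\subseteq\R$ be a totally real number field with embeddings $\sigma_1,\dots,\sigma_d$, where $\sigma_1$ is the inclusion. By a {\it newform} over $K$ we mean a cuspidal Hilbert newform $\ff$ whose weights $k_1,\dots,k_d$ are $\geq2$ and have the same parity. Put $k_0=\max k_i$. We normalize the Hecke eigenvalues $\lambda(\p)\in\Qb\subseteq\C$ so that the Hecke polynomial at a good prime is
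\[X^2-\lambda(\p)X+\psi(\p)\Nm(\p)^{k_0-1},\]
with $\psi$ of finite order. A {\it place above $p$} is a valuation $v$ of $\Qb$ with $v(p)=1$. It determines a prime $\p_v$ of $K$. If $p$ splits completely in $K$, then $v(\lambda(\p_v))\geq(k_0-k_1)/2$, and we say that $\ff$ is {\it ordinary at $v$} if equality holds. In parallel weight this just means that $\lambda(\p_v)$ is a $v$-adic unit. Our main theorem is as follows.

\begin{theorem}\label{main}
Let $\ff$ be a newform over $K$ with $k_1\geq3$, and let $L\supseteq K$ be any totally real number field. Then there are infinitely many primes $p$ such that $p$ splits completely in $L$ and $\ff$ is ordinary at a place above $p$. In fact, the number of such $p\leq x$ is not $O(x^\theta)$ for any $\theta<1/4$.
\end{theorem}

For $\Delta$ and $L=\Q$, the count in \cite{Delta} is much stronger than ours. The point of Theorem \ref{main} is that $K$, $\ff$ and $L$ are arbitrary.

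Let $X$ be a smooth projective variety over a totally real number field $K$. We say that $H^n(X)$ has a {\it modular factor} if, after replacing $K$ by a finite totally real extension, $H^n_{\text{\'et}}(X_{\Qb},\Qb_\ell)$ has a subquotient which is the Galois representation of a newform with $k_0=n+1$.

\begin{theorem}\label{main geometric}
Let $X$ be as above, and suppose $H^n(X)$ has a modular factor for some $n\geq2$.
\begin{enumerate}
\item Frobenius is not nilpotent on $H^n(X_\p,\OO_{X_\p})$ for infinitely many primes $\p$.
\item If $\sum_{i>0}\dim H^i(X,\OO_X)=1$, then the weak ordinarity conjecture holds for $X$, and Conjecture \ref{conj} holds for the section ring of every ample line bundle on $X_{\Qb}$.
\end{enumerate}
\end{theorem}

In the following case no modularity needs to be assumed.

\begin{corollary}\label{main corollary}
Let $X$ be a rigid Calabi--Yau threefold over a totally real number field. Then $X$ satisfies the weak ordinarity conjecture, and the section ring of every ample line bundle on $X_{\Qb}$ has dense $F$-pure type.
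\end{corollary}

We describe the proof of Theorem \ref{main}. If $f=\sum A(\nu)q^\nu$ has few ordinary primes, then its primitive in the first variable, $g=\sum A(\nu)\nu^{-1}q^\nu$, has few denominators. Over $\Q$ this observation is also the starting point of \cite{Delta}, and integral primitives of modular forms are studied in \cite{PZ}. The main new step is to pass to a totally real quadratic extension. At an inert prime, base change doubles the divisibility of the coefficients, and this makes $g$ congruent to an honest modular form. Thus the monomials in $g$ and its twists span a small space modulo many primes. On the other hand, we show that they are linearly independent in characteristic $0$. This produces a nonzero determinant that is divisible by too many primes for its size. The last step is in the spirit of the larger sieve \cite{Gallagher} and the $p$-adic determinant method \cite{HB}.

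All number fields are subfields of $\C$, and all varieties are geometrically connected. Section 2 collects the known results that we use. In Section 3 we prove that primitives of Hilbert cusp forms are algebraically independent. In Section 4 we reduce these primitives modulo primes and prove Theorem \ref{main}. In Section 5 we return to Du Bois singularities and prove Theorem \ref{main geometric} and Corollary \ref{main corollary}.

\section{Preliminaries}

A local ring $(R,\m)$ of characteristic $p>0$ is {\it $F$-injective} when Frobenius is injective on all the modules $H^i_\m(R)$, and a general ring is $F$-injective when its local rings are. A finitely generated $\Qb$-algebra has a model over a ring of $S$-integers in a number field. It has {\it dense $F$-injective type} (respectively, {\it dense $F$-pure type}) if infinitely many closed fibers of such a model are $F$-injective (respectively, $F$-pure).

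\begin{theorem}[{\it cf.} Theorem 4.4 in \cite{Ma}]\label{Ma}
Let $R$ be the section ring of an ample line bundle on a normal projective variety $X$ in characteristic $0$, with irrelevant ideal $\m$. Then $R$ is Du Bois if and only if $X$ is Du Bois and $[H^i_\m(R)]_{>0}=0$ for all $i$.
\end{theorem}

Next we fix notation for Hilbert modular forms. Let $F\subseteq\R$ be totally real of degree $d$, with ring of integers $\OO$ and different $\fd$. Let $\OO^+$ be the set of totally positive elements of $\OO$. We write $\nu_i=\sigma_i(\nu)$, so that $\nu_1=\nu$. For $z$ in the product $\HH^d$ of upper half planes we put $q^\nu=\exp(2\pi i\sum\nu_jz_j)$. For $\nu\in\OO^+$ we have $\Nm\nu\geq1$, and hence $(\Tr\nu)^{1-d}\leq\nu_i\leq\Tr\nu$.

For $\bk=(k_1,\dots,k_d)$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\in\SL_2(F)$, put
\[(f|\gamma)(z)=\prod_i(c_iz_i+e_i)^{-k_i}f(\gamma z).\]
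We write $S_\bk(\Gamma)$ for the space of cusp forms of weight $\bk$ on a congruence subgroup $\Gamma\subseteq\SL_2(\OO)$, and $\Gamma(N)$ for the principal congruence subgroup of level $N\in\Z_{>0}$. For a cusp form $f$, the function $|f(z)|\prod(\operatorname{Im}z_i)^{k_i/2}$ is bounded. We need only the leading term of the dimension formula.

\begin{theorem}[{\it cf.} \cite{Shimizu}]\label{dimension}
Suppose all $k_i\geq2$. There is a constant $C$, depending only on $F$ and $\bk$, such that for every congruence subgroup $\Gamma\subseteq\SL_2(\OO)$,
\[\limsup_{n\to\infty,\ n\text{ even}}n^{-d}\dim S_{n\bk}(\Gamma)\leq C\,[\SL_2(\OO):\Gamma].\]
\end{theorem}

Let $\ff$ be a newform over $F$, and put $h_i=(k_0-k_i)/2$. The Hecke eigenvalues $\lambda(\fa)$ are multiplicative in $\fa$. If $\alpha,\beta$ are the roots of the Hecke polynomial at a good prime $\p$, then $\lambda(\p^n)=\sum_{j=0}^n\alpha^j\beta^{n-j}$.

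\begin{theorem}[{\it cf.} Section 2 of \cite{Shimura} and Section 4 of \cite{Hida}]\label{newform}
Let $\ff$ be a newform over $F$.
\begin{enumerate}
\item The $\lambda(\fa)$ lie in a number field, and all their conjugates are bounded by a fixed power of $\Nm\fa$.
\item In the ring of all algebraic integers, $\lambda(\fa)$ belongs to the ideal generated by $\prod_i\sigma_i(\fa)^{h_i}$.
\item If $A(\nu)=\lambda(\nu\OO)\prod_i\nu_i^{-h_i}$, then $\sum_{\nu\in\OO^+}A(\nu)q^\nu\in S_\bk(\Gamma(N))$ for some $N$.
\end{enumerate}
\end{theorem}

A newform has an associated weakly compatible system of two-dimensional Galois representations, whose Frobenius polynomials are the Hecke polynomials. This system is pure of weight $k_0-1$, its determinant is totally odd, and its Hodge--Tate numbers at $\sigma_i$ are $h_i$ and $k_0-1-h_i$. We refer to \cite{Blasius} and Section 1 of \cite{PT} for these facts and for the terminology. In the other direction we have potential automorphy.

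\begin{theorem}[{\it cf.} Theorem A in \cite{PT}]\label{potential}
Consider a weakly compatible system of rank two over a totally real field. Suppose it is pure, has totally odd determinant, and has distinct Hodge--Tate numbers at each embedding. Then over some finite totally real extension it is attached to a regular algebraic cuspidal automorphic representation of $\GL_2$.
\end{theorem}

Cuspidality is automatic here. An algebraic character of a totally real field is a power of the cyclotomic character up to finite order, so a pure sum of two such characters has equal Hodge--Tate numbers.

\begin{remark}\label{base change}
Let $\ff$ be a newform over $K$ and let $F\supseteq K$ be totally real. A {\it base change} of $\ff$ to $F$ is a newform over $F$ whose compatible system is the restriction of that of $\ff$. Its weight at $\sigma$ is the weight of $\ff$ at $\sigma|_K$. If $\fP$ has relative degree $t$ over $\p$, then, with finitely many exceptions, its Hecke roots at $\fP$ are the $t$-th powers of those of $\ff$ at $\p$.
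\begin{enumerate}
\item By Theorem \ref{potential}, every totally real number field containing $K$ is contained in one to which $\ff$ has a base change.
\item By \cite{Langlands}, $\ff$ has a base change to every totally real quadratic extension of $K$. It is cuspidal for the reason just given.
\end{enumerate}
\end{remark}

\section{Analytic results}

In this section $F$ is totally real of degree $d\geq2$. We write points of $\HH^d$ as $(w,z')$ with $w\in\HH$ and $z'\in\HH^{d-1}$. We begin with a simple lemma.

\begin{lemma}\label{restriction}
Let $H$ be a holomorphic function on $\HH^d$ that is invariant under translation by $\OO$. If $H$ vanishes on $\HH\times\{z'\}$ for one $z'$, then $H=0$.
\end{lemma}
\begin{proof}
The image of $\OO$ under $(\sigma_2,\dots,\sigma_d)$ spans $\R^{d-1}$. It is stable under multiplication by a unit $u$ with $|u_i|<1$ for all $i\geq2$, and such a unit exists by Dirichlet's theorem. So the image contains arbitrarily short bases, and it is dense. Therefore $H$ vanishes on $\HH\times(z'+\R^{d-1})$, and hence everywhere.
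\end{proof}

\begin{theorem}\label{independence}
Suppose $k_1=k_2\geq3$. Let $f_j=\sum_{\nu\in\OO^+}A_j(\nu)q^\nu$, $0\leq j\leq r$, be linearly independent elements of $S_\bk(\Gamma(N))$. Then the functions
\[g_j=\sum_{\nu\in\OO^+}\frac{A_j(\nu)}{\nu}q^\nu,\qquad 0\leq j\leq r,\]
are algebraically independent over $\C$.
\end{theorem}
\begin{proof}
Put $k=k_1$, $f=(f_0,\dots,f_r)$ and $g=(g_0,\dots,g_r)$. The coefficients grow polynomially in $\Tr\nu$, so $g$ is holomorphic on $\HH^d$. We have $\partial g/\partial w=2\pi if$, and $g(w,z')\to0$ as $\operatorname{Im}w\to\infty$. Let $V\subseteq\C^{r+1}$ be the Zariski closure of the image of $g$. We have to show $V=\C^{r+1}$. By Lemma \ref{restriction}, $g(\HH\times\{z'\})$ is Zariski dense in $V$ for every $z'$.

We first note that $V$ is a cone. If $u\equiv1\pmod N$ is a totally positive unit, then the invariance of $f$ under $\operatorname{diag}(u,u^{-1})$ gives
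\[g(u^2z)=u_1^2\prod_iu_i^{-k_i}\cdot g(z).\]
The entries of $(k_1-2,k_2,\dots,k_d)$ are not all equal. So by Dirichlet's theorem we can choose $u$ such that this positive scalar is not $1$. Then $V$ is stable under infinitely many scalars, hence under all of them. It follows that
\[V_0=\{x\in\C^{r+1}\mid x+V\subseteq V\}\]
is a linear subspace, and that it is contained in $V$.

Fix $z'$ and write $\varphi(w)=f(w,z')$. For $w\in\HH$ and $s\in\HH\cup\R$, consider the Eichler integral
\[J(w,s)=\int_s^w\varphi(\zeta)(\zeta-s)^{k-2}d\zeta=(w-s)^{k-1}\int_0^1\varphi(s+t(w-s))\,t^{k-2}dt.\]
The last integrand is $O((\operatorname{Im}w)^{-k/2}t^{k/2-2})$, which is integrable because $k\geq3$. Hence $J(w,s)$ is holomorphic for $s\in\HH$ and continuous for $s\in\HH\cup\R$. The same bound shows that $J(s+iy,s)\to0$ as $y\to0^+$ when $s$ is real. Put $I(s)=J(i,s)$. By Cauchy's theorem and continuity,
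\begin{equation}\label{split}
J(w,s)=I(s)+Q(w,s),\qquad Q(w,s)=\int_i^w\varphi(\zeta)(\zeta-s)^{k-2}d\zeta.
\end{equation}
Here $Q(w,s)$ is a polynomial in $s$, and $I^{(k-1)}=(-1)^{k-1}(k-2)!\,\varphi$ on $\HH$.

Let $S$ be the set of numbers $-e/c$, where $(c,e)$ is the bottom row of some $\gamma\in\Gamma(N)$ with $c\neq0$. This set is nonempty and stable under translation by $N\OO$, so it is dense in $\R$. Take $s\in S$ and a corresponding $\gamma$. The modularity of $f$ gives
\[\frac{\partial}{\partial w}\,g(\gamma(w,z'))=c_\gamma\,(w-s)^{k-2}\varphi(w)\]
for a constant $c_\gamma\neq0$. As $w\to s$ vertically, the first coordinate of $\gamma(w,z')$ tends to $i\infty$ and the others are fixed, so $g(\gamma(w,z'))\to0$. Therefore $g(\gamma(w,z'))=c_\gamma J(w,s)$. Since $V$ is a cone, we conclude that
\begin{equation}\label{dense}
\{J(w,s)\mid w\in\HH\}\text{ is a Zariski dense subset of $V$ for every }s\in S.
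\end{equation}

Now consider
\[W=\{(s,x)\in\C\times\C^{r+1}\mid x+Q(w,s)\in V\text{ for all }w\in\HH\}.\]
This is an intersection of Zariski closed sets, so it is Zariski closed. By (\ref{split}) and (\ref{dense}), its fiber over $s\in S$ is $I(s)+V_0$.

Suppose $V\neq\C^{r+1}$. Then some nonzero linear form $\ell$ vanishes on $V_0$. The image of $W$ under $(s,x)\mapsto(s,\ell(x))$ is a constructible subset of $\C^2$, and its fiber over each point of the infinite set $S$ is a single point. So the image is not dense, and a nonzero polynomial $\Phi$ vanishes on it. We get $\Phi(s,\ell(I(s)))=0$ for $s\in S$. The same then holds on $\R$ by continuity, and on $\HH$ by the reflection principle. Thus $\ell\circ I$ is algebraic over $\C(s)$. Differentiating $k-1$ times, we see that $\ell\circ\varphi$ is algebraic over $\C(s)$.

On the other hand, for $\nu\in\OO^+$ and $y_1,\dots,y_d>0$ we have $\sum\nu_jy_j\geq d(y_1\cdots y_d)^{1/d}$. So $\varphi(iy)$ decays faster than every power of $y$ as $y\to\infty$. A nonzero algebraic function cannot do this, because it satisfies an equation over $\C[s]$ with nonzero constant term. Hence $\ell\circ\varphi=0$. Lemma \ref{restriction} now gives $\ell\circ f=0$, which contradicts the linear independence of the $f_j$.
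\end{proof}

\section{Characteristic $p>0$ results}

In this section we prove Theorem \ref{main}. Most of the work concerns a single cusp form, which need not be an eigenform.

\begin{setting}\label{setting}
Let $F$ be totally real of degree $d\geq2$. Suppose all $k_i\geq2$ and $k_1=k_2\geq3$. Let
\[f=\sum_{\nu\in\OO^+}A(\nu)q^\nu\in S_\bk(\Gamma(N)),\qquad A(1)=1.\]
We assume that the $A(\nu)$ are algebraic integers in a number field $E\supseteq F$, and that all conjugates of $A(\nu)$ are bounded by a fixed power of $\Tr\nu$.
\end{setting}

We order $F$ by comparing $(\Tr\nu,\nu_1)$ lexicographically. This order is compatible with addition, and $\OO^+$ has only $O(T^d)$ elements of trace at most $T$. So a nonzero series $\sum_{\nu\in\OO^+}c_\nu q^\nu$ over any field has a least exponent, which we call its {\it leading exponent}. Leading exponents add under multiplication.

We now construct some auxiliary forms. By the finiteness of the narrow class group and Dirichlet's theorem, there is a constant $\kappa\geq1$ such that every nonzero ideal $\fa\subseteq\OO$ contains an element $\xi$ with
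\begin{equation}\label{balanced}
\kappa^{-1}(\Nm\fa)^{1/d}\leq\xi_j\leq\kappa(\Nm\fa)^{1/d}\qquad(1\leq j\leq d).
\end{equation}
Choose a totally positive unit $u\equiv1\pmod N$ with $u_1>1>u_j$ for $j\geq2$, and put $\epsilon=u^2$. Then $\epsilon$ generates $F$, so $\epsilon-1,\epsilon^2-1,\dots,\epsilon^d-1$ is a $\Q$-basis of $F$. Since $A(\epsilon\nu)=A(\nu)\prod u_j^{k_j}$, each $A(\epsilon^i)$ is a unit.

Fix an integer $r\geq d$. Choose $M\in\Z_{>0}$ so large that, for $0\leq i\leq r$, every $\nu\in\OO^+$ with $\nu\equiv\epsilon^i\pmod M$ and $\nu\neq\epsilon^i$ satisfies $\Tr\nu>\kappa^2\Tr\epsilon^i$. Define
\begin{equation}\label{auxiliary}
f_i=\sum_{\nu\equiv\epsilon^i\ (M)}A(\nu)q^\nu,\qquad g_i=\sum_{\nu\equiv\epsilon^i\ (M)}\frac{A(\nu)}{\nu}q^\nu\qquad(0\leq i\leq r).
\end{equation}
Each $f_i$ is a linear combination of translates $f(z+x)$ with $x\in M^{-1}\fd^{-1}$. So after replacing $N$ by a multiple, we have $f_i\in S_\bk(\Gamma(N))$ for all $i$. By the choice of $M$, the leading exponent of $f_i(z)$ is $\epsilon^i$, and that of $f_i(\xi z)$ is $\xi\epsilon^i$ whenever $\xi$ satisfies (\ref{balanced}) for some $\fa$. The leading coefficients are units, so these statements remain true modulo every place. In particular the $f_i$ are linearly independent, and so $g_0,\dots,g_r$ are algebraically independent by Theorem \ref{independence}.

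The constants implied by $\ll$ below may depend on all these choices. For a prime $\p\nmid N\fd$ of $F$, let $\Gamma_\p$ be the group of matrices in $\Gamma(N)$ whose lower left entry lies in $N\p^2$. We need two lemmas about forms on $\Gamma_\p$. The first is the usual computation of the level of a twist.

\begin{lemma}\label{twist}
Let $\chi$ be a character of $(\OO/\p)^\times$, extended by zero, and let $f_{i,\chi}$ be obtained from $f_i$ by multiplying the coefficient of $q^\nu$ by $\chi(\nu)$. Then $f_{i,\chi}$ is a cusp form of weight $\bk$, and $f_{i,\chi}|\gamma=\chi(e)^2f_{i,\chi}$ for all $\gamma=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)\in\Gamma_\p$.
\end{lemma}
\begin{proof}
As $x$ runs over $N\p^{-1}/N\OO$, the functions $\exp(2\pi i\Tr(\nu x))$ run over the additive characters of $\OO/\p$. Write $\chi(\nu)=\sum_xc_x\exp(2\pi i\Tr(\nu x))$ and $t_x=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Then $f_{i,\chi}=\sum_xc_x\,f_i|t_x$. We have
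\[t_x\gamma t_{-e^2x}=\begin{pmatrix}a+xc&b-xebc-x^2e^2c\\c&e-ce^2x\end{pmatrix}\in\Gamma(N).\]
Hence $f_{i,\chi}|\gamma=\sum_xc_x\,f_i|t_{e^2x}$. This is the series obtained from $f_i$ by multiplying the coefficient of $q^\nu$ by $\chi(e^2\nu)$.
\end{proof}

The second lemma is a bound of the type introduced by Sturm \cite{Sturm}. We will need it when $v$ lies above $\p$, and the exponent $2/d$ is essential. The proof counts leading exponents, as in Okounkov's construction \cite{Okounkov}.

\begin{lemma}\label{sturm}
Let $v$ be any place, and let $H\in S_{m\bk}(\Gamma_\p)$ have exponents in $\OO^+$ and $v$-integral algebraic coefficients. Suppose the reduction of $H$ modulo $v$ is nonzero, with leading exponent $\mu$. Then
\[\Tr\mu\ll m(\Nm\p)^{2/d},\]
with a constant independent of $v$, $\p$, $m$ and $H$.
\end{lemma}
\begin{proof}
Put $B=(\Nm\p)^{2/d}$ and choose $\xi\in\p^2$ satisfying (\ref{balanced}) for $\fa=\p^2$. Let $\Gamma'\subseteq\Gamma_\p$ be the group of matrices in $\Gamma(N)$ with lower left entry in $N\xi\OO$. The ideal $\xi\p^{-2}$ has bounded norm, so $N\xi$ has a bounded number of prime factors. Hence $[\SL_2(\OO):\Gamma']\ll\Nm\xi$. The forms $f_i(z)$, $f_i(\xi z)$ and $H$ are all cusp forms on $\Gamma'$.

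For $a=(a_1,\dots,a_d)\in\Z_{\geq0}^d$, write $|a|=\sum a_i$ and $[a]=\sum a_i(\epsilon^i-1)$. The elements $\epsilon^i-1$ generate a subgroup of fixed finite index in $\OO$. So there is a finite set $U\subseteq\Z_{\geq0}^d$ with $\#U\gg\Nm\xi$ such that the elements $[a]$, $a\in U$, are distinct modulo $\xi$.

Let $n$ be a large even integer. For $a\in U$, for $b\in\Z_{\geq0}^d$ with $|b|\leq mn$, and for $0\leq j\leq n$, consider the product
\[\Big(f_0(z)^{mn-|a|}\prod_{i=1}^df_i(z)^{a_i}\Big)\Big(f_0(\xi z)^{mn-|b|}\prod_{i=1}^df_i(\xi z)^{b_i}\Big)\Big(f_0(z)^{m(n-j)}H(z)^j\Big).\]
It belongs to $S_{3mn\bk}(\Gamma')$, and its leading exponent modulo $v$ is
\begin{equation}\label{exponents}
(2+\xi)mn+[a]+\xi[b]+j(\mu-m).
\end{equation}
For fixed $j$ these exponents are distinct, since we can first recover $a$ by reducing modulo $\xi$, and then recover $b$. There are $\gg(\Nm\xi)(mn)^d$ of them. When $n$ is large, their traces lie in an interval of length at most $C_1Bmn$, where $C_1$ depends only on $\epsilon$ and $\kappa$.

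Put $t=\Tr(\mu-m)=\Tr\mu-md$. We may assume $t>0$. Let $j$ run over the multiples of $\lfloor C_1Bmn/t\rfloor+1$ in $[0,n]$. Different values of $j$ then give disjoint sets of exponents (\ref{exponents}). The number of these values is at least $n/(C_1Bmn/t+1)$, which tends to $t/(C_1Bm)$ as $n\to\infty$.

Forms whose reductions have distinct leading exponents are linearly independent over $\Qb$, and hence over $\C$. Letting $n\to\infty$ and applying Theorem \ref{dimension}, we obtain
\[(\Nm\xi)\,m^d\cdot\frac{t}{Bm}\ll(\Nm\xi)\,m^d.\]
So $t\ll Bm$, as required.
\end{proof}

We call a prime $\q$ of $F$ a {\it denominator prime} of $f$ if $v(A(\nu))<v(\nu)$ for some $\nu\in\OO^+$ and some place $v$ inducing $\q$. The next theorem is the heart of the paper. It says that extra divisibility at primes of degree two forces denominators elsewhere.

\begin{theorem}\label{core}
Let $f$ be as in Setting \ref{setting}. Let $\cP$ be a set of rational primes of positive lower natural density. Suppose that above each $p\in\cP$ there is a place $v_p$ which induces a prime of $F$ of norm $p^2$ and satisfies
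\begin{equation}\label{double}
v_p(A(\nu))\geq2v_p(\nu)\quad\text{for all }\nu\in\OO^+.
\end{equation}
Then the number of denominator primes of $f$ of norm at most $x$ is not $O(x^\theta)$ for any $\theta<1/4$.
\end{theorem}
\begin{proof}
Suppose this number is $O(x^\theta)$ with $0<\theta<1/4$. Choose $\eta$ with $4\theta<\eta<1$, and put $s=1/(1-\eta)$. We carry out the construction (\ref{auxiliary}) with
\[r>d+4(d+2)s,\]
and we remove from $\cP$ the primes dividing $N\Nm\fd$.

Let $m$ be a positive integer and put $D=\binom{m+r}{r}$. Let $\mathcal M$ be the matrix whose rows list the Fourier coefficients of the $D$ monomials of degree $m$ in $g_0,\dots,g_r$. Its columns are indexed by $\OO^+$ and its entries lie in $E$. It has rank $D$, because the $g_i$ are algebraically independent. From now on, implied constants may depend on everything chosen before $m$, but not on $m$.

We first bound the rank of $\mathcal M$ modulo $v_p$. Let $p\in\cP$, and let $\p$ be the prime of $F$ induced by $v_p$. By (\ref{double}), $\mathcal M$ is $v_p$-integral. Let $\rho(p)$ be the rank of its reduction. Let $\chi$ be the inverse Teichm\"uller character of $(\OO/\p)^\times$, so that $\chi(\nu)\equiv\nu^{-1}\pmod{v_p}$ for $\nu\notin\p$. For $\nu\in\p$, condition (\ref{double}) gives $A(\nu)/\nu\equiv0\pmod{v_p}$. Therefore
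\[g_i\equiv f_{i,\chi}\pmod{v_p}.\]
So every nonzero vector in the row space of $\mathcal M$ modulo $v_p$ is the reduction of a $v_p$-integral homogeneous polynomial $H$ of degree $m$ in the $f_{i,\chi}$. By Lemma \ref{twist}, $H^{p^2-1}\in S_{(p^2-1)m\bk}(\Gamma_\p)$. We apply Lemma \ref{sturm} to this power and divide by $p^2-1$. It follows that the leading exponent of $H$ modulo $v_p$ has trace at most
\[T(p)=C_2\,mp^{4/d}\]
for a constant $C_2\geq2$. Hence the columns of trace at most $T(p)$ already have rank $\rho(p)$ modulo $v_p$. In particular,
\begin{equation}\label{rank}
\rho(p)\ll m^dp^4.
\end{equation}

Next we estimate the minors of $\mathcal M$. Let $T\geq2$, and let $\delta\neq0$ be a $j\times j$ minor formed from columns of trace at most $T$. Each of its entries is a sum of at most $T^{O(m)}$ products of $m$ numbers $A(\nu)/\nu$ with $\Tr\nu\leq T$. All conjugates of these numbers are at most $T^{O(1)}$ in absolute value, and $j\leq T^{O(1)}$. Thus
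\[\log|\Nm_{E/\Q}\delta|\leq O(jm\log T).\]
To clear denominators, put
\[\fb=\prod_\q\q^{\lfloor d\log T/\log\Nm\q\rfloor},\]
where $\q$ runs over the denominator primes of norm at most $T^d$. By assumption, $\log\Nm\fb\ll T^{d\theta}\log T$. If $\Tr\nu\leq T$, then $\Nm\nu\leq T^d$, and so $\fb A(\nu)/\nu\subseteq\OO_E$. Hence $\fb^{jm}\delta\OO_E$ is a nonzero integral ideal. If $p\in\cP$ and $\rho(p)<j$, then the theory of elementary divisors shows that this ideal is divisible by the $(j-\rho(p))$-th power of the prime of $E$ induced by $v_p$. Taking norms, we get
\begin{equation}\label{product}
\sum_{p\in\cP}\max\{j-\rho(p),0\}\log p\ll jm\,T^{d\theta}\log T.
\end{equation}

Finally we compare the two estimates. Since $\mathcal M$ has rank $D$, we have $\rho(p)=D$ for all large $p\in\cP$. For $1\leq j\leq D$, let $P_j$ be the least $p\in\cP$ with $\rho(p)\geq j$. There is a nonzero $j\times j$ minor formed from columns of trace at most $T(P_j)$, so (\ref{product}) holds with $T=T(P_j)$. If $i\leq j$, then every $p\in\cP$ with $p<P_i$ has $j-\rho(p)\geq j-i+1$. Moreover $x\ll1+\sum_{p\in\cP,\,p<x}\log p$, because $\cP$ has positive lower density. Using $4\theta<\eta$, we obtain
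\begin{equation}\label{recursion}
(j-i+1)P_i\ll Dm^{d+2}P_j^\eta\qquad(1\leq i\leq j\leq D).
\end{equation}

Put $n_i=D+1-i$. Choose $i$ such that $n_i^sP_i$ is maximal, and take $j=i+\lfloor n_i/2\rfloor\leq D$. Both $j-i+1$ and $n_j$ are at least $n_i/2$. By maximality, $P_j\leq2^sP_i$. So (\ref{recursion}) gives $n_iP_i^{1-\eta}\ll Dm^{d+2}$, that is,
\[n_i^sP_i\ll D^sm^{(d+2)s}.\]
By maximality again, the same bound holds for the index $h=\lceil D/2\rceil$. Since $n_h\geq D/2$, we find $P_h\ll m^{(d+2)s}$. Now (\ref{rank}) yields
\[m^r\ll D\leq2\rho(P_h)\ll m^{d+4(d+2)s}.\]
For large $m$ this contradicts the choice of $r$.
\end{proof}

In Theorem \ref{main} we have no control over the primes that do not split in $L$. We will make them harmless by enlarging the field until their norms are at least $p^5$. In the proof of the next lemma, the case $\ell=2$ is the argument of Diller and Dress \cite{DD}.

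\begin{lemma}\label{degree five}
Let $L$ be a totally real Galois number field. There is a totally real Galois number field $L'\supseteq L$ such that every element of $\Gal(L'/\Q)$ that is nontrivial on $L$ has order at least $5$.
\end{lemma}
\begin{proof}
Let $\Omega$ be the field of all totally real algebraic numbers. We claim that $\Gal(\Omega/\Q)$ is torsion free. Otherwise it has an element of prime order $\ell$. Let $\Omega_0$ be its fixed field, so that $[\Omega:\Omega_0]=\ell$.

Suppose $\ell=2$. Then $\Omega=\Omega_0(\sqrt a)$, where $a$ is totally positive and hence a sum of squares in $\Omega_0$. Since $a$ is not a square, some $b=1+t^2$ with $0\neq t\in\Omega_0$ is not a square in $\Omega_0$. Thus $\Omega=\Omega_0(\sqrt b)$. The element $b+\sqrt b$ is totally positive, so it is a square in $\Omega$. Its norm $bt^2$ is then a square in $\Omega_0$, a contradiction.

Suppose $\ell$ is odd. Since $\Z_\ell$ is torsion free, $\Omega_0$ contains the cyclotomic $\Z_\ell$-extension of $\Q$. So its local degrees at all finite places are divisible by $\ell^\infty$, and therefore $H^2(\Omega_0,\Z/\ell)=0$ by \cite[II.3.3, Proposition 9]{Serre}. It follows that $\Omega$ is contained in a cyclic extension of $\Omega_0$ of degree $\ell^2$. A Galois extension of odd degree of a totally real field is totally real, so this is again a contradiction. The claim is proved.

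Now let $L'$ run over the totally real Galois number fields containing $L$. The sets
\[\{\sigma\in\Gal(\Omega/\Q)\mid\sigma|_L\neq1,\ \sigma^{12}|_{L'}=1\}\]
form a directed family of compact sets, and by the claim their intersection is empty. So one of them is empty, and the corresponding $L'$ has the required property.
\end{proof}

We can now prove Theorem \ref{main}, which we restate.

\begin{theorem}\label{main 2}
Let $\ff$ be a newform over $K$ with $k_1\geq3$, and let $L\supseteq K$ be a totally real number field. Let $\Sigma$ be the set of primes $p$ such that $p$ splits completely in $L$ and $\ff$ is ordinary at a place above $p$. Then $\#\{p\in\Sigma\mid p\leq x\}$ is not $O(x^\theta)$ for any $\theta<1/4$.
\end{theorem}
\begin{proof}
Suppose the count is $O(x^\theta)$, where we may take $1/5\leq\theta<1/4$. Replacing $L$ by its Galois closure does not change $\Sigma$, so we assume $L$ is Galois. Let $L'$ be given by Lemma \ref{degree five}. By Remark \ref{base change}, $\ff$ has a base change to a totally real field $F'\supseteq L'$. Choose a real quadratic field $K_2$ not contained in the Galois closure of $F'$, and put $F=F'K_2$. By Remark \ref{base change} again, $\ff$ has a base change $\ff_F$ to $F$. We denote its eigenvalues by $\lambda_F$.

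Let $f=\sum A(\nu)q^\nu$ be the cusp form attached to $\ff_F$ by Theorem \ref{newform}. Two embeddings of $F$ extend the inclusion of $F'$, and $\ff_F$ has weight $k_1$ at both. So $f$ is as in Setting \ref{setting}. Let $E$ be a number field containing all conjugates of $F$ and all eigenvalues of $\ff$ and $\ff_F$. We call $p$ {\it exceptional} if it ramifies in $E$, or if it lies below a prime which divides one of the two levels or at which the relation between the Hecke roots in Remark \ref{base change} fails. There are finitely many exceptional primes.

Let $p\notin\Sigma$ be a non-exceptional prime that splits completely in $L$, and let $v$ be a place above $p$. Let $\p$ and $\fP$ be the induced primes of $K$ and $F$, and write $\Nm\fP=p^t$. We claim that
\begin{equation}\label{divisibility}
v(A(\nu))\geq t\,v(\nu)\quad\text{for all }\nu\in\OO^+.
\end{equation}
Let $\alpha,\beta$ be the Hecke roots of $\ff$ at $\p$. Since $p$ is unramified in $E$ and $\ff$ is not ordinary at $v$, we have $v(\alpha+\beta)\geq h_1+1$. We also have
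\[v(\alpha\beta)=k_0-1=2h_1+k_1-1\geq2(h_1+1).\]
Hence $v(\alpha),v(\beta)\geq h_1+1$. The Hecke roots at $\fP$ are $\alpha^t$ and $\beta^t$, so
\[v(\lambda_F(\fP^n))\geq nt(h_1+1).\]
Exactly $t$ embeddings $\sigma$ of $F$ satisfy $v(\sigma(\fP))>0$, and for these $v(\sigma(\fP))=1$. Each of them restricts to the inclusion of $K$, because $\p$ is unramified of degree one. So the exponent $h_i$ attached to each of them equals $h_1$. Now write $\nu\OO=\fP^n\fa$ with $\fa$ prime to $\fP$, so that $n=v(\nu)$. Applying Theorem \ref{newform}(2) to $\fa$, we get
\[v(A(\nu))\geq v(\lambda_F(\fP^n))-nth_1\geq nt.\]
This proves (\ref{divisibility}).

By (\ref{divisibility}), every denominator prime of $f$ lies above an exceptional prime, a prime in $\Sigma$, or a non-exceptional prime $p$ that does not split completely in $L$. In the last case its norm is at least $p^5$, because $F\supseteq L'$. So the number of denominator primes of norm at most $x$ is $O(x^\theta+x^{1/5})=O(x^\theta)$.

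Let $\cP$ be the set of non-exceptional primes $p\notin\Sigma$ that split completely in $F'$ and are inert in $K_2$. Since $\Sigma$ has density zero, $\cP$ has positive density by the Chebotarev theorem. For $p\in\cP$, every prime of $F$ above $p$ has norm $p^2$, and (\ref{divisibility}) holds with $t=2$. This contradicts Theorem \ref{core}.
\end{proof}

\section{Characteristic $0$ results}

In this section we apply Theorem \ref{main 2} to varieties and singularities over number fields. We start with the action of Frobenius on coherent cohomology.

\begin{theorem}\label{nonnilpotent}
Let $X$ be a smooth projective variety over a totally real number field $K$. Suppose $n\geq2$ and $H^n(X)$ has a modular factor. Then there are infinitely many primes $\p$ of degree one such that Frobenius is not nilpotent on $H^n(X_\p,\OO_{X_\p})$.
\end{theorem}
\begin{proof}
The conclusion over a finite extension of $K$ implies the conclusion over $K$. So we may assume that the modular factor comes from a newform $\ff$ over $K$. We embed $K$ in $\R$ in such a way that $k_1=k_0=n+1\geq3$. By Theorem \ref{main 2}, there are infinitely many primes $p$, split completely in $K$, with a place $v$ above $p$ such that $v(\lambda(\p))=0$ for $\p=\p_v$. We discard the finitely many $p$ that equal $\ell$ or lie below a bad prime of $X$ or $\ff$.

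One of the Hecke roots at $\p$ is a $v$-adic unit. Let $Y$ be the geometric fiber of $X$ at $\p$. The characteristic polynomial of Frobenius on $H^n_{\text{\'et}}(Y,\Q_\ell)$ has integer coefficients and agrees with the one on crystalline cohomology \cite{KM}. So $H^n_{\rm crys}(Y)\otimes\Q$ has a nonzero part of slope $0$. The dimension of this part is that of $H^n_{\text{\'et}}(Y,\Q_p)$ by \cite[II.5]{Illusie}. Hence $H^n_{\text{\'et}}(Y,\Z/p)\neq0$. By the Artin--Schreier sequence, this group is the set of vectors in $H^n(Y,\OO_Y)$ fixed by Frobenius. Thus Frobenius is not nilpotent on $H^n(Y,\OO_Y)$, and the same holds for $X_\p$.
\end{proof}

To pass to section rings we need to control Frobenius in negative degrees. The following lemma is due to Hara \cite{Hara} and to Mehta and Srinivas \cite{MeS}. We recall the short argument.

\begin{lemma}\label{negative}
Let $X$ be a smooth projective variety of dimension $e\geq1$ over a number field, and let $\sL$ be ample. For all but finitely many primes $\p$, the Frobenius map
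\[H^e(X_\p,\sL^{-j})\to H^e(X_\p,\sL^{-pj})\]
is injective for every $j>0$, where $p$ is the residue characteristic.
\end{lemma}
\begin{proof}
We use Akizuki--Nakano vanishing and semicontinuity for bounded $j$, and Serre vanishing and duality on a model of $X$ for large $j$. They show that for almost all $\p$ and all $j>0$,
\[H^a(X_\p,\Omega^b\otimes\sL^{-j})=0\ \ (a+b<e),\qquad H^a(X_\p,\Omega^b\otimes\sL^{-pj})=0\ \ (a<e).\]
Let $B^i\subseteq Z^i\subseteq F_*\Omega^i$ be the sheaves of exact and closed forms, where $F$ now denotes Frobenius. The Cartier operator and the differential give exact sequences
\[0\to B^i\to Z^i\to\Omega^i\to0,\qquad0\to Z^i\to F_*\Omega^i\to B^{i+1}\to0.\]
For $1\leq i\leq e$, the two vanishing statements therefore give
\[H^{e-i}(B^i\otimes\sL^{-j})\hookrightarrow H^{e-i}(Z^i\otimes\sL^{-j})\twoheadleftarrow H^{e-i-1}(B^{i+1}\otimes\sL^{-j}).\]
By descending induction on $i$, we get $H^{e-1}(B^1\otimes\sL^{-j})=0$. The lemma now follows from the sequence $0\to\OO_{X_\p}\to F_*\OO_{X_\p}\to B^1\to0$.
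\end{proof}

The next theorem, together with Theorem \ref{nonnilpotent}, proves Theorem \ref{main geometric}.

\begin{theorem}\label{cones}
Let $X$ be as in Theorem \ref{nonnilpotent}, and suppose $\sum_{i>0}\dim H^i(X,\OO_X)=1$. Then $X$ satisfies the weak ordinarity conjecture. Moreover, if $R$ is the section ring of an ample line bundle $\sL$ on $X_{\Qb}$, then the following are equivalent:
\begin{enumerate}
\item $R$ is Du Bois.
\item $R$ has dense $F$-injective type.
\end{enumerate}
\end{theorem}
\begin{proof}
For almost all $\p$, the space $\bigoplus_{i>0}H^i(X_\p,\OO_{X_\p})$ is one-dimensional. By Theorem \ref{nonnilpotent}, Frobenius is nonzero on it, and hence bijective, for infinitely many $\p$. This proves the first assertion. Bijectivity persists under finite extensions of the residue field, so we may now enlarge $K$ to an arbitrary number field over which $\sL$ is defined.

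The implication $(2)\Rightarrow(1)$ is the main theorem of \cite{Schwede}. Assume $(1)$ and put $e=\dim X$. By Theorem \ref{Ma}, $H^i(X,\sL^j)=0$ for $i>0$ and $j>0$. By Kodaira vanishing, the same holds for $i<e$ and $j<0$. As in the proof of Lemma \ref{negative}, these statements remain true on $X_\p$ for almost all $\p$. For almost all $\p$, the reduction $R(\p)$ of $R$ is therefore the section ring of $\sL$ on $X_\p$. It is normal, and it is regular away from its irrelevant ideal $\m$. We have $H^0_\m(R(\p))=H^1_\m(R(\p))=0$ and
\[H^{i+1}_\m(R(\p))=\bigoplus_{j\in\Z}H^i(X_\p,\sL^j)\qquad(i\geq1).\]
The only summands that can be nonzero are those with $j=0$, and those with $i=e$ and $j<0$. Frobenius is injective on the former for infinitely many $\p$ by the first paragraph, and on the latter for almost all $\p$ by Lemma \ref{negative}. Since Frobenius multiplies degrees by $p$, it follows that $R(\p)$ is $F$-injective for infinitely many $\p$.
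\end{proof}

Recall that a {\it rigid Calabi--Yau threefold} is a smooth projective threefold $X$ with $\omega_X\cong\OO_X$, $H^1(X,\OO_X)=H^2(X,\OO_X)=0$ and $h^{2,1}(X)=0$.

\begin{corollary}
Let $X$ be a rigid Calabi--Yau threefold over a totally real number field. Then $X$ satisfies the weak ordinarity conjecture, and the section ring $R$ of every ample line bundle on $X_{\Qb}$ has dense $F$-pure type.
\end{corollary}
\begin{proof}
The groups $H^3_{\text{\'et}}(X_{\Qb},\Q_\ell)$ give a weakly compatible system of rank two, pure of weight $3$, with Hodge--Tate numbers $\{0,3\}$. By Poincar\'e duality its determinant is $\Q_\ell(-3)$, which is totally odd. By Theorem \ref{potential}, over some totally real extension it is the system of a newform of parallel weight $4$. So Theorem \ref{cones} applies.

By Kodaira vanishing and Theorem \ref{Ma}, $R$ is Du Bois, and hence it has dense $F$-injective type. Moreover $R$ is Cohen--Macaulay with $\omega_R\cong R$, and the same is true of almost all its reductions. A Gorenstein $F$-injective ring is $F$-pure \cite{Fedder}, so $R$ has dense $F$-pure type.
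\end{proof}

\begin{remark}
Non-parallel weights give examples that are not rigid, even over $\Q$. Let $X$ be the blowup of the Consani--Scholten quintic threefold at its nodes. Then $h^{3,0}=h^{2,1}=1$ and $H^1(X,\OO_X)=H^2(X,\OO_X)=0$. By \cite{DPS}, $H^3(X)$ is induced from the representation of a newform of weight $(2,4)$ over $\Q(\sqrt5)$. So Theorem \ref{cones} applies to $X$. Here it matters that Theorem \ref{main} produces split primes, since by Theorem \ref{newform}(2) the Hecke eigenvalue at an inert prime is never a unit.
\end{remark}

\begin{remark}
Conjecture \ref{conj} remains open in general. Our method finds one ordinary place above $p$ at a time, and this is why Theorem \ref{cones} requires the higher cohomology of $\OO_X$ to be one-dimensional. We do not obtain ordinarity at all places above $p$ simultaneously, nor a positive density of ordinary primes.
\end{remark}

\begin{thebibliography}{DPS12}

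\bibitem[arX26]{Delta} {\it A positive proportion of primes are ordinary for Ramanujan's discriminant}, preprint (2026), arXiv:2612.16169.

\bibitem[BMS18]{BMS} B. Bhatt, L. Ma and K. Schwede, {\it The dualizing complex of $F$-injective and Du Bois singularities}, Math. Z. {\bf 288} (2018).

\bibitem[BST17]{BST} B. Bhatt, K. Schwede and S. Takagi, {\it The weak ordinarity conjecture and $F$-singularities}, Adv. Stud. Pure Math. {\bf 74} (2017).

\bibitem[Bla06]{Blasius} D. Blasius, {\it Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem[BZ09]{BZ} F. Bogomolov and Yu. Zarhin, {\it Ordinary reduction of K3 surfaces}, Cent. Eur. J. Math. {\bf 7} (2009).

\bibitem[DPS12]{DPS} L. Dieulefait, A. Pacetti and M. Sch\"utt, {\it Modularity of the Consani--Scholten quintic}, Doc. Math. {\bf 17} (2012).

\bibitem[DD65]{DD} J. Diller and A. Dress, {\it Zur Galoistheorie pythagoreischer K\"orper}, Arch. Math. {\bf 16} (1965).

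\bibitem[Fed83]{Fedder} R. Fedder, {\it $F$-purity and rational singularity}, Trans. Amer. Math. Soc. {\bf 278} (1983).

\bibitem[FT13]{FT} O. Fujino and S. Takagi, {\it On the $F$-purity of isolated log canonical singularities}, Compos. Math. {\bf 149} (2013).

\bibitem[Gal71]{Gallagher} P. X. Gallagher, {\it A larger sieve}, Acta Arith. {\bf 18} (1971).

\bibitem[Gee09]{Gee} T. Gee, {\it The Sato--Tate conjecture for modular forms of weight $3$}, Doc. Math. {\bf 14} (2009).

\bibitem[Har98]{Hara} N. Hara, {\it A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. {\bf 120} (1998).

\bibitem[HB02]{HB} D. R. Heath-Brown, {\it The density of rational points on curves and surfaces}, Ann. of Math. {\bf 155} (2002).

\bibitem[Hid88]{Hida} H. Hida, {\it On $p$-adic Hecke algebras for $\GL_2$ over totally real fields}, Ann. of Math. {\bf 128} (1988).

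\bibitem[Ill79]{Illusie} L. Illusie, {\it Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. {\bf 12} (1979).

\bibitem[KM74]{KM} N. Katz and W. Messing, {\it Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. {\bf 23} (1974).

\bibitem[Lan80]{Langlands} R. P. Langlands, {\it Base change for $\GL(2)$}, Ann. of Math. Stud. {\bf 96}, Princeton University Press, 1980.

\bibitem[Ma15]{Ma} L. Ma, {\it $F$-injectivity and Buchsbaum singularities}, Math. Ann. {\bf 362} (2015), arXiv:1308.0149.

\bibitem[MeS97]{MeS} V. B. Mehta and V. Srinivas, {\it A characterization of rational singularities}, Asian J. Math. {\bf 1} (1997).

\bibitem[MS11]{MS} M. Musta\c{t}\u{a} and V. Srinivas, {\it Ordinary varieties and the comparison between multiplier ideals and test ideals}, Nagoya Math. J. {\bf 204} (2011).

\bibitem[Ogu82]{Ogus} A. Ogus, {\it Hodge cycles and crystalline cohomology}, in Lecture Notes in Math. {\bf 900}, Springer, 1982.

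\bibitem[Oko96]{Okounkov} A. Okounkov, {\it Brunn--Minkowski inequality for multiplicities}, Invent. Math. {\bf 125} (1996).

\bibitem[PZ22]{PZ} V. Pa\c{s}ol and W. Zudilin, {\it Magnetic (quasi-)modular forms}, Nagoya Math. J. {\bf 248} (2022), arXiv:2009.14609.

\bibitem[PT15]{PT} S. Patrikis and R. Taylor, {\it Automorphy and irreducibility of some $l$-adic representations}, Compos. Math. {\bf 151} (2015), arXiv:1307.1640.

\bibitem[Sch09]{Schwede} K. Schwede, {\it $F$-injective singularities are Du Bois}, Amer. J. Math. {\bf 131} (2009).

\bibitem[Ser97]{Serre} J.-P. Serre, {\it Galois cohomology}, Springer, 1997.

\bibitem[Shi63]{Shimizu} H. Shimizu, {\it On discontinuous groups operating on the product of the upper half planes}, Ann. of Math. {\bf 77} (1963).

\bibitem[Shi78]{Shimura} G. Shimura, {\it The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. {\bf 45} (1978).

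\bibitem[Stu87]{Sturm} J. Sturm, {\it On the congruence of modular forms}, in Lecture Notes in Math. {\bf 1240}, Springer, 1987.

\bibitem[Suh20]{Suh} J. Suh, {\it Ordinary primes in Hilbert modular varieties}, Compos. Math. {\bf 156} (2020).

\end{thebibliography}
\end{document}
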